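# Through the Crackle: Learning Manifolds under Unknown Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a compact manifold $M\subset\mathbb R^d$ from samples corrupted by independent, spherically symmetric noise. The law of the noise is unknown, its size is arbitrary, and it need not have a density or any moments. We show that the distribution of the data determines $M$ among manifolds of codimension at least two. Smooth connected hypersurfaces can also be admitted, apart from a rigid exceptional class. Some exception is necessary: in $\mathbb R^4$, a 2-sphere and a copy of $S^2\times S^1$ can generate identical data.

In codimension at least two we construct an estimator that is told nothing about the noise and returns the homotopy type of $M$, with probability $1-\alpha$, from $O(d+\log(1/\alpha))$ samples. Its Hausdorff error is $O((\log\log n/\log n)^2)$. This rate cannot be improved even when the noise is Gaussian with known variance.

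## 1. Introduction

This paper asks how much of a manifold survives the addition of noise about which almost nothing is known. We observe
$$Y_i=X_i+Z_i,\qquad i=1,\dots,n,\tag{1.1}$$
where the $X_i$ have a law $\mu$ with compact support $M\subset\mathbb R^d$, the $Z_i$ have a law $\nu$, and all these variables are independent. The aim is to recover $M$, or at least its homology.

Niyogi, Smale and Weinberger [15, 16] did this with a union of balls around the sample points, for noise that is small and either bounded or Gaussian. Adler, Bobrowski and Weinberger [1] explained why that method goes no further. Under exponential or power-law noise the union of balls *crackles*: spurious cycles appear, and more data does not remove them. Under any of their noise laws, a growing core also swallows the manifold. They concluded that recovery theorems should not be expected for such noise, and that a remedy would probably require knowing the tail of $\nu$. The crackle itself has since been described in detail (see [17] and its references).

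Progress on recovery has relied on extra information about $\nu$. Distance-to-measure methods [6] require the noise to be small. For large noise of known law, deconvolution recovers the homology [2]. Large Gaussian noise is treated in [12] and, under a convexity condition on $M$, in [9]. Parametric noise around affine subspaces is treated in [5].

The closest results for large and unknown noise are those of Gassiat, Le Corff and Lehéricy [11] and Capitao-Miniconi, Gassiat and Lehéricy [4]. The latter estimate compact supports, with no smoothness assumption, at the rate $1/\log n$ up to powers of $\log\log n$. Both papers require the coordinates of the noise to split into two independent blocks. By Maxwell's theorem, a spherically symmetric law with this property is Gaussian. Their results therefore cover neither of the two noise laws that crackle in [1].

We show that the spherical symmetry shared by the examples in [1] is already enough.

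### 1.1. A sample of the results

Suppose that $M$ is a closed manifold of codimension at least two, and that $\nu$ is any rotation invariant law. Then the law of $Y_1$ determines $\mu$ among measures on such manifolds, and hence determines $\nu$. This remains true if the noise has been distorted by an unknown invertible linear map.

The obstruction to a more general statement is topological. It appears only when $M$ separates space. A round sphere, for example, cannot be told from a point surrounded by noise. We show that a smooth connected hypersurface can cause such confusion only if all its inward normal chords have the same length and meet it orthogonally at both ends. No non-convex closed curve in the plane, and no surface of genus at least two in $\mathbb R^3$, has this property.

For finite samples, fix the usual bounds on the dimension, reach and density of the manifold, and a bound on one quantile of one coordinate of $Z_1$. In codimension at least two, we construct a manifold $M_n$ from the data such that
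$$\mathbb P\big(H_*(M_n)\not\cong H_*(M)\big)\le e^{-cn}\qquad\text{for } n\ge Cd .$$
The constants do not depend on $d$ or on any other feature of the noise. The noise vectors may typically have length of order $\sqrt d$ while $M$ lies in the unit ball, so no sample point need be near $M$.

### 1.2. On the proofs and their sources

Rotation invariant noise multiplies the Fourier transform of $\mu$ by a radial function. That the transform modulo radial factors is unchanged by such noise is the basis of the theory of blur invariants [10]. Our task is to show that a measure on a manifold has no radial factor of its own to lose. Such a factor would make $\mu$ a non-radiating source for a Helmholtz equation, a familiar notion in inverse scattering [13]. For hypersurfaces this leads to a high frequency argument in the spirit of Berenstein's work on the Pompeiu problem [3].

For the rates, we extract about $\log n/\log\log n$ harmonic moments of $\mu$, although the data may have no moments at all. These control the Newtonian potential of $\mu$ far from $M$, and we continue that information inwards. Moment orders of this size are also used in [4, 11, 19], and projection to a subspace of bounded dimension is used in [9].

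### 1.3. Disclaimers

Our estimator minimises a distance over a class of manifolds, and we make no claim about computing it efficiently. We have not tracked how the constants depend on the reach or the scale of the noise. For hypersurfaces we obtain no explicit Hausdorff rate, and we do not decide which of the exceptional ones can actually be confused with something else.

Finally, some strong symmetry of the noise is needed. Invariance under $z\mapsto -z$ is not enough, since the uniform law on a centred circle would then itself count as noise.

## 2. Results

Throughout, $d\ge2$, $B_r(x)$ is a closed ball, $B_r=B_r(0)$, and $d_H$ is Hausdorff distance. A probability measure is *isotropic* if it is invariant under all orthogonal maps. It is *elliptical* if it is the image of an isotropic measure under an invertible linear map. The proofs are all in Section 3.

### 2.1. Thin Sets Cannot Be Hidden

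Call a compact set *thin* if it has Lebesgue measure zero and its complement is connected. By Alexander duality, the second condition says that its Čech cohomology vanishes in degree $d-1$. Every compact set of Hausdorff dimension less than $d-1$ is thin.

**Theorem 2.1.** *Let $\mu_1,\mu_2$ be probability measures with thin supports, and let $\nu_1,\nu_2$ be elliptical. If $\mu_1*\nu_1=\mu_2*\nu_2$, then $\mu_1=\mu_2$ and $\nu_1=\nu_2$.*

The Fourier transforms of the noise laws are allowed to vanish, even outside a bounded set.

### 2.2. How a Hypersurface Can Hide

Let $M$ be a $C^\infty$ closed connected hypersurface, bounding the domain $\Omega$, with inward unit normal $\mathbf n$. Call $M$ *self-parallel* if there is an $L>0$ such that, for every $x\in M$, the segment from $x$ to $x+L\mathbf n(x)$ lies in $\overline\Omega$ and ends orthogonally on $M$. Examples are the boundaries of smooth convex bodies of constant width, and of narrow tubes around connected submanifolds of codimension at least two.

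Let $\mathcal I$ be the class of probability measures whose support is either thin, or a $C^\infty$ closed connected hypersurface that is not self-parallel.

**Theorem 2.2.** *Let $\mu_1,\mu_2\in\mathcal I$, and let $\nu_1,\nu_2$ be isotropic. If $\mu_1*\nu_1=\mu_2*\nu_2$, then $\mu_1=\mu_2$ and $\nu_1=\nu_2$.*

The exceptional class is small, but it contains more ambiguity than that between a sphere and a point.

**Proposition 2.3.**

(a) *A self-parallel curve in $\mathbb R^2$ is convex. A self-parallel surface in $\mathbb R^3$ is convex or is a torus.*

(b) *Let $d\ge4$, and let $\mu_0$ be uniform on the unit sphere of $\mathbb R^3\times\{0\}$. There are a measure $\mu$, with smooth positive density on a hypersurface diffeomorphic to $S^2\times S^{d-3}$, and isotropic laws $\nu_0,\nu$, such that $\mu_0*\nu_0=\mu*\nu$.*

### 2.3. How to Recover the Homology

Fix $1\le m\le d-2$, $0<\tau\le1$ and $a,b>0$. Let $\mathcal M$ be the class of probability measures $\mu$ whose support is a closed $m$-dimensional $C^1$ submanifold $M\subset B_1$ of reach at least $\tau$, and which satisfy
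$$a r^m\le\mu(B_r(x))\le b r^m,\qquad x\in M,\ 0<r\le1.\tag{2.1}$$
Densities bounded above and below satisfy such a condition. For $\sigma\ge1$, let $\mathcal N_\sigma$ be the class of isotropic laws under which the first coordinate exceeds $\sigma$ in absolute value with probability at most $1/8$. Every isotropic law belongs to some $\mathcal N_\sigma$.

Write $P^\omega$ for the image of $P$ under $y\mapsto\omega\cdot y$, and $\gamma$ for the standard normal law on $\mathbb R$. Define
$$\|P-P'\|=\sup_{|\omega|=1,\ t\in\mathbb R}\big|\big((P-P')^\omega*\gamma\big)(-\infty,t]\big| .$$
Let $P_n$ be the empirical measure of the data. Choose $\mu_n\in\mathcal M$ and an isotropic $\nu_n$ that minimise $\|P_n-\mu_n*\nu_n\|$ to within $1/n$, and set $M_n=\operatorname{supp}\mu_n$. This estimator uses neither $\nu$ nor $\sigma$.

**Theorem 2.4.** *There are $c,C>0$, depending only on $m,\tau,a,b,\sigma$, with the following property. Let the data follow (1.1) with $\mu\in\mathcal M$ and $\nu\in\mathcal N_\sigma$, and allow a fraction $\eta\geq 0$ of the points to be replaced arbitrarily. Let $0<\alpha<1$, and suppose that*
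$$\varepsilon:=\sqrt{\frac{d+\log(1/\alpha)}{n}}+\eta\le c .$$
*Then, with probability at least $1-\alpha$, the manifold $M_n$ is homotopy equivalent to $M$, and*
$$d_H(M_n,M)\le C\left(\frac{\log\log(1/\varepsilon)}{\log(1/\varepsilon)}\right)^2 .$$

Taking $\eta=0$, and $\alpha=e^{-c'n}$ or $\alpha=1/n$, gives the following.

**Corollary 2.5.** *Uniformly over $\mu\in\mathcal M$ and $\nu\in\mathcal N_\sigma$, and with constants independent of $d$,*
$$\mathbb P(M_n\not\simeq M)\le e^{-cn}\quad\text{for } n\ge Cd,$$
$$\mathbb E\,d_H(M_n,M)\le C\Big(\frac{\log\log n}{\log n}\Big)^2\quad\text{for } n\ge\max(C,d^2).$$

The first conclusion has a version that admits hypersurfaces.

**Theorem 2.6.** *Let $\mathcal K\subset\mathcal I$ be a weakly compact family of measures in $B_1$. Suppose that their supports are closed manifolds of reach at least $\tau$, and that they satisfy the lower bound in (2.1) for some $a,m>0$. Define $M_n$ with $\mathcal K$ in place of $\mathcal M$. Then $\mathbb P(M_n\not\simeq M)\le Ce^{-cn}$ for all $\mu\in\mathcal K$ and $\nu\in\mathcal N_\sigma$, with constants depending only on $\mathcal K$ and $\sigma$.*

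### 2.4. Knowing the Noise Does Not Improve the Rate

The following bound comes from a standard moment matching argument (cf. [19]). We include it to show that Corollary 2.5 is sharp.

**Theorem 2.7.** *Suppose that $\tau,a$ are small enough and $b$ is large enough, depending only on $m$. Let $\nu=N(0,\sigma_0^2I)$, with $\sigma_0>0$ known. There is $c=c(\sigma_0)>0$ such that, for all large $n$, every estimator $M'_n$ satisfies*
$$\sup_{\mu\in\mathcal M}\mathbb E\,d_H(M_n',M)\ge c\Big(\frac{\log\log n}{\log n}\Big)^2 .$$

This noise belongs to $\mathcal N_\sigma$ when $\sigma_0\le\sigma/2$. So the minimax risk over all of $\mathcal N_\sigma$ has the same order as that for a single known Gaussian law.

## 3. Proofs

### 3.1. Identifiability - Notation and General Lemmas

For a compactly supported probability measure $\mu$, the transform $\widehat\mu(\zeta)=\int e^{i\zeta\cdot x}d\mu(x)$ is entire on $\mathbb C^d$. Put $q(\zeta)=\sum_j\zeta_j^2$. Call $\lambda\in\mathbb C$ a *root* of $\mu$ if $\widehat\mu$ vanishes on the whole quadric $\{q=\lambda\}$. Since $\widehat\mu(0)=1$, zero is never a root.

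**Lemma 3.1.** *If $\lambda$ is a root of $\mu$, then the equation*
$$-(\Delta+\lambda)u=\mu\tag{3.1}$$
*has a compactly supported distributional solution. Any such solution is a nonzero function in $W^{1,p}(\mathbb R^d)$ for $1<p<d/(d-1)$, and vanishes on the unbounded component of the complement of $\operatorname{supp}\mu$.*

*Proof.* The gradient of $q$ does not vanish on the quadric, so $\widehat\mu/(q-\lambda)$ is entire. By [14, Theorem 7.3.2], this is equivalent to the existence of a compactly supported solution.

Any such solution equals $E*\mu$, where $E$ is a fundamental solution of $-(\Delta+\lambda)$. Both $E$ and $\nabla E$ are locally in $L^p$ for the stated $p$. Off $\operatorname{supp}\mu$ the solution is real analytic, and it vanishes near infinity. ∎

**Lemma 3.2.** *Let $\mu_1,\mu_2$ have compact supports of Lebesgue measure zero, and finitely many roots each. If $\widehat\mu_1(\xi)/\widehat\mu_2(\xi)$ depends only on $|\xi|$ for real $\xi$ near $0$, then $\mu_1=\mu_2$.*

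*Proof.* The function $k\mapsto\widehat\mu_1(ke_1)/\widehat\mu_2(ke_1)$ is even and meromorphic. It therefore equals $h(k^2)$, where $h$ is meromorphic on $\mathbb C$ and $h(0)=1$. Write $h=f_1/f_2$, with $f_1,f_2$ entire and without common zeros. Then
$$f_2(q)\,\widehat\mu_1=f_1(q)\,\widehat\mu_2$$
near $0$ in $\mathbb R^d$, and hence on $\mathbb C^d$. So every zero of $f_i$ is a root of $\mu_i$.

It follows that $h=e^{g}P/Q$, where $P,Q$ are coprime polynomials, $P(0)=Q(0)=1$, and $g$ is entire with $g(0)=0$. The entire function $e^{g(k^2)}$ is a quotient of entire functions of order at most one, so it has order at most one. Thus $g(k^2)$ is affine in $k$. Being even, it is zero. Consequently
$$Q(-\Delta)\mu_1=P(-\Delta)\mu_2 .$$

Choose polynomials with $P'P+Q'Q=1$ (the primes are labels), and set $w=P'(-\Delta)\mu_1+Q'(-\Delta)\mu_2$. Then
$$P(-\Delta)w=\mu_1,\qquad Q(-\Delta)w=\mu_2,$$
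and $w$ is supported on a compact null set. Suppose that $P(z)=(z-\lambda)P_1(z)$. Then $P_1(-\Delta)w$ solves (3.1) for $\mu_1$. By Lemma 3.1 it is a nonzero function, which is impossible for a distribution supported on a null set. Hence $P=1$. Likewise $Q=1$. ∎

Suppose now that $\mu_1*\nu_1=\mu_2*\nu_2$. Near the origin we have
$$\widehat\mu_1/\widehat\mu_2=\widehat\nu_2/\widehat\nu_1.\tag{3.2}$$
Once $\mu_1=\mu_2$ is known, $\nu_1=\nu_2$ follows, since $\widehat\mu_1\ne0$ on a dense subset of $\mathbb R^d$.

### 3.2. Identifiability - Thin Sets

*Proof of Theorem 2.1.* A measure with thin support has no roots, since the function in Lemma 3.1 would vanish almost everywhere. Thinness is preserved by invertible linear maps. So the transform of such a measure vanishes identically on no quadric $\{q'=\lambda\}$ with $q'$ a positive definite real quadratic form.

After a linear change of coordinates, $\widehat\nu_1$ is a function of $q_1=\sum\xi_j^2$, and $\widehat\nu_2$ is a function of $q_2=\sum a_j\xi_j^2$, with all $a_j>0$. If the $a_j$ are equal, apply (3.2) and Lemma 3.2. Assume that they are not.

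By (3.2), the meromorphic function $G=\widehat\mu_1/\widehat\mu_2$ is even in each coordinate. Multiply its numerator and denominator by the transforms $\widehat\mu_2(\pm\zeta_1,\dots,\pm\zeta_d)$ over all nontrivial choices of sign. Both become entire functions that are even in each coordinate. Thus $G(\zeta)=H(\zeta_1^2,\dots,\zeta_d^2)$, where $H$ is a quotient of entire functions equal to $1$ at the origin.

Put $\ell_1(s)=\sum s_j$ and $\ell_2(s)=\sum a_js_j$. For small $s$ in the positive orthant, (3.2) says that $\log H(s)$ is a function of $\ell_1(s)$ plus a function of $\ell_2(s)$. Choose real vectors $v_1,v_2$ with $\ell_i(v_j)=\delta_{ij}$. Then $\log H$ is annihilated by $\partial_{v_1}\partial_{v_2}$, and by all derivatives along $\ker\ell_1\cap\ker\ell_2$. This holds on an open real set, and so near $0$ in $\mathbb C^d$. Therefore
$$G=h_1(q_1)\,h_2(q_2),\qquad h_i(t):=H(tv_i),$$
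and the $h_i$ are meromorphic on $\mathbb C$ with $h_i(0)=1$.

Suppose that $h_2(\lambda)=0$. The quadric $\{q_2=\lambda\}$ is a connected complex manifold on which $q_1$ is not constant. So $h_1(q_1)$ is finite on a dense subset of it, and $\widehat\mu_1$ vanishes on the whole quadric. This was excluded above. The same argument excludes poles of $h_2$, and zeros and poles of $h_1$.

Hence $G$ is entire and has no zeros. On each complex line through $0$ it is even and of order at most one, so it equals $1$. ∎

### 3.3. Identifiability - Hypersurfaces

**Lemma 3.3.** *Let the support of $\mu$ be a $C^\infty$ closed connected hypersurface $M$. If $\mu$ has infinitely many roots, then $M$ is self-parallel.*

*Proof.* Let $\lambda$ be a root and let $u$ be as in Lemma 3.1. Since $u$ vanishes outside $\overline\Omega$, it lies in $W_0^{1,p}(\Omega)$, and it solves $\Delta u=-\lambda u$ in $\Omega$. By elliptic regularity it is a Dirichlet eigenfunction, smooth on $\overline\Omega$, with $\lambda=k^2>0$.

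Equation (3.1) now reads $\mu=g\,dS$, where $g=-\partial_{\mathbf n}u$. So $g$ is smooth and does not depend on the root. Rellich's identity
$$2k^2\int_\Omega|u|^2=-\int_M(x\cdot\mathbf n)\,g^2\,dS$$
shows that $\|u\|_{L^2}$ is bounded uniformly over the roots. The Dirichlet spectrum is discrete, so there are roots with $k\to\infty$.

Fix a point of $M$ at which $g\ne0$, and take it as the origin. Let $e=\mathbf n(0)$, let $\ell=\mathbb Re$, and let $[0,x_1]$ be the component of $\ell\cap\overline\Omega$ containing $0$. We claim that $\ell$ is normal to $M$ at $x_1$.

Suppose not. At a point where $\ell$ is normal to $M$, it crosses $M$. So $0$ is the only such point in $[0,x_1]$, and also in a slightly longer segment, whose endpoints we may choose outside $\overline\Omega$. Hence there is a smooth function $\chi$ of $x\cdot e$, equal to $1$ near $0$, such that:

- $\operatorname{supp}\nabla\chi\cap\overline\Omega$ does not meet $\ell$;
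- $0$ is the only point of $\operatorname{supp}\chi$ at which $\ell$ meets $M$ normally.

Define
$$w_k(x)=\int_{S^{d-1}}e^{ik\Psi(x,\omega)}\,d\omega,\qquad\Psi(x,\omega)=x\cdot\omega+i(1-e\cdot\omega).$$
Then $(\Delta+k^2)w_k=0$. We have $\operatorname{Im}\Psi\ge0$, with equality only at $\omega=e$, and there $d_\omega\Psi=0$ only if $x\in\ell$. By non-stationary phase [14, Theorem 7.7.1], $w_k$ and $\nabla w_k$ are $O(k^{-N})$ for every $N$ on compact sets disjoint from $\ell$. Along the roots we therefore have
$$\int\chi w_k\,d\mu=-\int_\Omega u\,(\Delta+k^2)(\chi w_k)\,dx=O(k^{-N}).\tag{3.3}$$

The left side is an oscillatory integral over $M\times S^{d-1}$ with amplitude $\chi g$. On the support of the amplitude, the only critical point of $\Psi$ with $\operatorname{Im}\Psi=0$ is $(0,e)$. Parametrise $M$ and $S^{d-1}$ near this point as graphs over $e^\perp$, with coordinates $y$ and $\theta$. Then
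$$\Psi=y\cdot\theta+\tfrac12\,y\cdot Sy+\tfrac i2|\theta|^2+O\big(|(y,\theta)|^3\big),$$
where $S$ is real and symmetric. The Hessian has determinant $\det(iS-I)\ne0$. By stationary phase [14, Theorem 7.7.5], the left side of (3.3) equals $c\,g(0)k^{1-d}+O(k^{-d})$ with $c\ne0$. This contradiction proves the claim.

The set $\{g\ne0\}$ is dense in $M$. So for a dense set of $x$ there is a segment $[x,x+L(x)\mathbf n(x)]\subset\overline\Omega$ that ends orthogonally on $M$. The lengths are bounded above and away from zero, and limits of such segments are of the same kind. Hence there is one for every $x\in M$.

Such a segment is a component of the intersection of its line with $\overline\Omega$, so it is unique. Thus $L$ is continuous, and then smooth by the implicit function theorem. Differentiate $x+L(x)\mathbf n(x)\in M$ along $M$ and take the inner product with $\mathbf n(x)$. This gives $dL=0$, so $L$ is constant. ∎

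*Proof of Theorem 2.2.* By Lemmas 3.1 and 3.3, every measure in $\mathcal I$ has finitely many roots. Apply (3.2) and Lemma 3.2. ∎

*Proof of Proposition 2.3.* (a) The map $\varphi(x)=x+L\mathbf n(x)$ is a smooth involution of $M$, so its differential is invertible. Hence no principal curvature equals $1/L$, and the number $j$ of principal curvatures exceeding $1/L$ is constant.

Suppose that $j=0$. Then $F(x,t)=x+t\mathbf n(x)$ is a local diffeomorphism from $M\times[0,L]$ to $\overline\Omega$, taking boundary to boundary and interior to interior. It is therefore a covering map, and counting preimages of points of $M$ shows that it has two sheets. Its fibres are the pairs $(x,t)$, $(\varphi(x),L-t)$. So $F(M\times\{L/2\})$ is an embedded closed hypersurface. It is one-sided, because $M$ is connected and $\mathbf n\circ\varphi=-\mathbf n$. No such hypersurface exists in $\mathbb R^d$.

Thus $j\ge1$. If $j=d-1$, all curvatures are positive and $M$ is convex. If $d=3$ and $j=1$, the directions of larger curvature form a line field, so $M$ is a torus.

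(b) Fix $0<r<1$. Let $\omega$ be uniform on $S^2$. Independently, let $\theta=(\theta_1,\theta')\in S^{d-3}$ have density $1+r\theta_1$ with respect to the uniform law. Let $\mu$ be the law of $((1+r\theta_1)\omega,\ r\theta')$.

Write $\xi=(\xi_0,\xi')\in\mathbb R^3\times\mathbb R^{d-3}$, and let $\mathbb E_0$ denote the uniform average over $\theta$. Since $\widehat\mu_0(\xi)=\sin|\xi_0|/|\xi_0|$, the symmetry $\theta_1\mapsto-\theta_1$ gives
$$\widehat\mu(\xi)=\mathbb E_0\,\frac{\sin((1+r\theta_1)|\xi_0|)}{|\xi_0|}\,e^{ir\theta'\cdot\xi'}=\widehat\mu_0(\xi)\;\mathbb E_0\,e^{ir\theta\cdot(|\xi_0|,\xi')} .$$
The last factor depends only on $|\xi|$. The same relation therefore holds between the rotational averages $\bar\mu$ and $\bar\mu_0$. Hence $\mu_0*\bar\mu=\mu*\bar\mu_0$. ∎

### 3.4. Stability - Removing the Noise

Theorem 2.4 rests on the following deterministic estimate. In this subsection and the next, constants depend only on $m,\tau,a,b,\sigma$ unless otherwise indicated.

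**Proposition 3.4.** *Let $\mu_1,\mu_2\in\mathcal M$ have supports $M_1,M_2$. Let $\nu_1\in\mathcal N_\sigma$, and let $\nu_2$ be isotropic. If $T\ge C$ is an integer and $\|\mu_1*\nu_1-\mu_2*\nu_2\|\le T^{-4T}$, then $d_H(M_1,M_2)\le CT^{-2}$.*

In the next two lemmas $\nu_1,\nu_2$ are as in the proposition, and $\mu_1,\mu_2$ are any probability measures on $B_2$. Put $\varepsilon=\|\mu_1*\nu_1-\mu_2*\nu_2\|$. For unit vectors $\omega,\omega'$, define the signed measure
$$\rho=\mu_1^\omega*\mu_2^{\omega'}-\mu_1^{\omega'}*\mu_2^{\omega}.$$
It is supported in $[-4,4]$ and has total variation at most $2$.

**Lemma 3.5.** $\displaystyle\int_{|k|\le1/(2\sigma)}|\widehat\rho(k)|^2\,dk\le C\varepsilon$.

*Proof.* Let $R=\mu_1*\nu_1-\mu_2*\nu_2$. The projections $\nu_i^\omega$ do not depend on $\omega$, so the terms containing $\nu_2$ cancel in the identity
$$R^\omega*\mu_2^{\omega'}-R^{\omega'}*\mu_2^\omega=\rho*\nu_1^\omega .$$
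Hence the distribution function $F$ of $\rho*\nu_1^\omega*\gamma$ satisfies $|F|\le2\varepsilon$.

The transform $\phi$ of $\nu_1^\omega*\gamma$ is real. For $|k|\le1/\sigma$ it satisfies
$$\phi(k)\ge\big(\tfrac78\cos1-\tfrac18\big)e^{-1/2}>\tfrac15 .$$
Fix a smooth $\psi\ge0$, supported in $[-1/\sigma,1/\sigma]$ and equal to $1$ on the middle half of this interval. Let $f=\widehat\psi*\rho$. Then $\|f'\|_{L^1}\le C$, and
$$\int\psi\,\phi\,|\widehat\rho|^2\,dk=\int f\,dF=-\int f'F\,dt\le C\varepsilon .\qquad∎$$

**Lemma 3.6.** *Suppose that $T\ge C$ and $\varepsilon\le T^{-4T}$. Then, for all orthonormal $e,e'$ and all $0\le j\le T$,*
$$\Big|\int(x\cdot e+i\,x\cdot e')^j\,d(\mu_1-\mu_2)\Big|\le e^{-T}.\tag{3.4}$$

*Proof.* On $[-1,1]$, the Taylor polynomial of $\widehat\rho$ of degree $2T-1$ differs from $\widehat\rho$ by at most $2\cdot16^T/(2T)!\le C^TT^{-2T}$. By Lemma 3.5, its $L^2$ norm on $|k|\le1/(2\sigma)$ is at most $C^TT^{-2T}$. Expanding in Legendre polynomials gives a bound of the same form for its coefficients. Thus, for $j\le T$,
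$$\Big|\int t^j\,d\rho\Big|\le j!\,C^TT^{-2T}\le(C/T)^T .$$

Now fix $\omega'$ and take $\omega=e\cos\theta+e'\sin\theta$. With $z=x\cdot e+i\,x\cdot e'$ we have $\omega\cdot x=(ze^{-i\theta}+\bar ze^{i\theta})/2$. So $\int t^jd\rho$ is a trigonometric polynomial in $\theta$, in which the coefficient of $e^{-ij\theta}$ is $2^{-j}\int z^j\,d(\mu_1-\mu_2)$. The left side of (3.4) is therefore at most $(2C/T)^T$, which is less than $e^{-T}$ for large $T$. ∎

### 3.5. Stability - From Moments to Geometry

Assume the hypotheses of Proposition 3.4, and let $\delta=d_H(M_1,M_2)>0$. Translate so that the origin is a point of one manifold at distance $\delta$ from the other. Both manifolds now lie in $B_2$, and translation does not change $\varepsilon$, so (3.4) holds.

From here on we use only (3.4), which is symmetric in the two measures. We may therefore assume that $0\in M_2$, and that a nearest point of $M_1$ is $p=\delta v$ with $|v|=1$.

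We use two facts about a closed submanifold $M$ of reach at least $\tau$ [8, Theorems 4.8 and 4.18]. First,
$$\operatorname{dist}(y-x,T_xM)\le\frac{|y-x|^2}{2\tau},\qquad x,y\in M,\tag{3.5}$$
and this inequality characterises the reach bound. Second, at distances less than $\tau$ from $M$ the nearest point map is continuous, and the distance function is $C^1$ off $M$.

**Lemma 3.7.** *There is a subspace $V\ni v$, of dimension $D$ with $m+2\le D\le C$, such that the orthogonal projections $\mu_i'$ of the $\mu_i$ to $V$, and their supports $K_i$, have the following properties.*

(i) *For $r\le1$, the set $K=K_1\cup K_2$ is covered by $Cr^{-m}$ balls of radius $r$ centred in $K$.*

(ii) *$\mu_i'(B_r)\le Cr^m$ for all $r>0$. Also $\mu_2'(B_r)\ge ar^m$ for $r\le1$, and $\mu_1'(B_r)\ge a(r/2)^m$ for $2\delta\le r\le1$.*

(iii) *$|x|\ge\delta/2$ on $K_1$.*

(iv) *Suppose that $\delta<\tau$. With $s=x\cdot v$ and $A=8/\tau$, we have $|s-\delta|\le A|x|^2$ on $K_1$ and $|s|\le A|x|^2$ on $K_2$.*

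*Proof.* By (2.1), each $M_i$ has an $r$-net of at most $Cr^{-m}$ points. This gives (i) for any $V$. Let $V$ be spanned by $v$, $T_pM_1$, $T_0M_2$ and $\tau/8$-nets of both manifolds, enlarged if necessary to dimension $m+2$. Let $\pi$ be the projection onto $V$.

For $x\in M_1$ we have $|x-p|\le|x|+\delta\le2|x|$. By (3.5),
$$\operatorname{dist}(x,V)\le\min\Big(\frac{|x-p|^2}{2\tau},\frac\tau8\Big)\le\frac{|x-p|}4\le\frac{|x|}2 .$$
The same holds on $M_2$, with $0$ in place of $p$. Thus $|x|/2\le|\pi x|\le|x|$ on both manifolds. Together with (2.1), this gives (ii) and (iii).

The vector $v$ is normal to $M_1$ at $p$. If $\delta<\tau$, it is also normal to $M_2$ at $0$, because the distance to $M_1$ is maximal on $M_2$ at $0$ and has gradient $-v$ there. Now (iv) follows from (3.5), since $\pi$ preserves $x\cdot v$ and $|x-p|\le4|\pi x|$ on $M_1$. ∎

We now work in $V\cong\mathbb R^D$, where $D\ge3$. The bound (3.4) holds for $\mu_1',\mu_2'$ whenever $e,e'\in V$. Consider the potential
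$$u(y)=\int|y-x|^{2-D}\,d(\mu_1'-\mu_2')(x),\qquad y\notin K.$$

We shall use the two-constants theorem [18, Section 4.3]. It says that if a holomorphic function on a bounded planar domain $U$ is bounded by $C$, and by $C\beta\le C$ on a segment $J\subset U$, then it is bounded at $t$ by $C\beta^{\varpi(t)}$. Here $\varpi(t)$ is the harmonic measure of $J$ in $U\setminus J$, seen from $t$.

**Lemma 3.8.** *For every $r_1\in(0,1]$ there are $c,C>0$, depending also on $r_1$, such that $|u(y)|\le Ce^{-cT}$ whenever $\operatorname{dist}(y,K)\ge r_1$.*

*Proof.* First let $|y|\ge4$, and put $e=y/|y|$. For $|x|<|y|$,
$$|y-x|^{2-D}=\text{average over unit vectors }e'\perp e\text{ of }\ \big(|y|-x\cdot e-i\,x\cdot e'\big)^{2-D}.$$
Indeed, both sides are harmonic in $x$ and symmetric about the axis $\mathbb Re$, and they agree on that axis. Expand in powers of $x\cdot e+i\,x\cdot e'$. Use (3.4) for $j\le T$, and $|x|\le2$ for $j>T$. This gives
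$$|u(y)|\le\sum_{j\ge0}\binom{j+D-3}{j}4^{-j}\Big(e^{-T}\mathbf 1_{j\le T}+2^{j+1}\mathbf 1_{j>T}\Big)\le Ce^{-cT}.$$

Now let $|y|<4$. Cover $K$ as in (i), with $r\le r_1/4$, and double the radii. The rays from $y$ that meet a doubled ball form a proportion at most $Cr^{-m}(r/r_1)^{D-1}$ of all rays. Since $m\le D-2$, this is less than one for some $r$ depending only on $r_1$ and the fixed parameters. So some ray $y+t\omega$, $t\ge0$, stays at distance at least $r$ from $K$.

For $x\in K$, write $|y+t\omega-x|^2=(t-z)(t-\bar z)$. Both $z$ and $\bar z$ are at distance at least $r$ from $[0,\infty)$. Hence $t\mapsto u(y+t\omega)$ extends holomorphically to the $r/2$-neighbourhood of $[0,10]$, where it is bounded by $2(r/2)^{2-D}$. On $[8,10]$ it is at most $Ce^{-cT}$, by the first case. Apply the two-constants theorem at $t=0$. ∎

**Lemma 3.9.** *For every $\delta_0\in(0,1]$ there is a constant $C(\delta_0)$ such that $\delta\ge\delta_0$ implies $T\le C(\delta_0)$.*

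*Proof.* Let $y\notin K$ and $|y|\le\delta_0/4$. By (ii) and $m\le D-2$,
$$\int|y-x|^{2-D}d\mu_2'\ge\int(|y|+|x|)^{2-D}d\mu_2'\ge c\int_{|y|}^1r^{m+1-D}dr\ge c\log\frac1{|y|}.$$
By (iii), the potential of $\mu_1'$ at $y$ is at most $(\delta_0/4)^{2-D}$. So $u\le-1$ off $K$ in a ball about $0$ whose radius depends only on $\delta_0$ and the fixed parameters.

By (i), the $r_1$-neighbourhood of $K$ has volume at most $Cr_1^{D-m}$. For a small $r_1=r_1(\delta_0)$ it does not cover this ball. Lemma 3.8 then gives $1\le Ce^{-cT}$. ∎

It remains to treat small $\delta$. The two measures may have quite different densities, and near $K$ this affects $u$ far more than the displacement $\delta$ does. We remove that effect by taking the odd part of $u$ along the common normal.

**Lemma 3.10.** *There is $\delta_0>0$ such that $\delta<\delta_0$ implies $\delta\le CT^{-2}$.*

*Proof.* We take $\delta_0<\tau$, so that (iv) holds.

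*Step 1: the kernel.* With $s=x\cdot v$, define
$$\Phi_t(x)=\int_{-1}^1\big(t^2-2\theta ts+|x|^2\big)^{-D/2}\,d\theta .$$
Integrating a derivative in $\theta$ shows that, for real $t$ in the set $\Gamma$ defined below,
$$u(tv)-u(-tv)=(D-2)\,t\int s\,\Phi_t\,d(\mu_1'-\mu_2').\tag{3.6}$$

For $x\in K$ and $|\theta|\le1$, factor $t^2-2\theta ts+|x|^2=(t-z)(t-\bar z)$. Here $|z|=|x|$, and by (iv), $|\operatorname{Re}z|\le|s|\le\delta+A|z|^2$. Consider the convex set
$$\Gamma=\{t\in\mathbb C:\ \operatorname{Re}t\ge4\delta,\ \ 16A|t|^2\le\operatorname{Re}t\}.$$
For $t\in\Gamma$ we have
$$|t-z|,\ |t-\bar z|\ \ge\ \frac{\operatorname{Re}t}{6|t|}\,(|t|+|x|).\tag{3.7}$$
If $|z|\ge2|t|$, this is immediate. Otherwise $|\operatorname{Re}z|\le\delta+4A|t|^2\le\frac12\operatorname{Re}t$ and $|t|+|x|\le3|t|$, which again gives (3.7).

So $\Phi_t(x)$ extends holomorphically to $\Gamma$. Writing $\kappa(t)=(|t|/\operatorname{Re}t)^D$, we have
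$$|\Phi_t(x)|\le C\kappa(t)\,(|t|+|x|)^{-D}.\tag{3.8}$$

On the disc $|t|\le|x|/2$, the function $\Phi_t(x)$ is also holomorphic, even in $t$, and bounded by $C|x|^{-D}$. The two extensions agree where both are defined, since they agree for real $t$. On this disc the Schwarz lemma gives $|\Phi_t-\Phi_0|\le C|t|^2|x|^{-D-2}$.

Let $\Lambda\ge2$, and suppose that $t,\Lambda t\in\Gamma$. Use the last bound when $|x|\ge2\Lambda|t|$, and (3.8) otherwise. We obtain
$$|\Phi_t-\Phi_{\Lambda t}|\le C_\Lambda\,\kappa(t)\,|t|^2(|t|+|x|)^{-D-2}.$$
By (ii), $\int(|t|+|x|)^{-j}d\mu_i'\le C|t|^{m-j}$ for $j=D$ and $j=D+2$. Hence
$$\int|\Phi_t-\Phi_{\Lambda t}|\,d\mu_i'\le C_\Lambda\kappa(t)|t|^{m-D},\qquad\int|x|^2|\Phi_t-\Phi_{\Lambda t}|\,d\mu_i'\le C_\Lambda\kappa(t)|t|^{m+2-D}.\tag{3.9}$$

*Step 2: a lower bound.* Define
$$W(t)=\int s\,(\Phi_t-\Phi_{\Lambda t})\,d(\mu_1'-\mu_2').$$
Let $r$ be real, with $r,\Lambda r\in\Gamma$. Then $\Phi_r$ is positive, and $\Phi_r\ge2(2r)^{-D}$ on $K\cap B_r$. By (ii) and (3.8),
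$$\int\Phi_r\,d\mu_1'\ge c_1r^{m-D},\qquad\int\Phi_{\Lambda r}\,d\mu_1'\le C_1(\Lambda r)^{m-D},$$
where $c_1,C_1$ do not depend on $\Lambda$. Fix $\Lambda$ so that $C_1\Lambda^{m-D}\le c_1/2$.

In $W(r)$, replace $s$ by $\delta$ on $K_1$ and by $0$ on $K_2$. The error is controlled by (iv) and (3.9), so
$$W(r)\ge\big(\tfrac12c_1\delta-C_2r^2\big)\,r^{m-D}.$$
Fix $c_0\in(0,1]$ with $C_2c_0^2\le c_1/4$, and set
$$r=c_0\sqrt\delta,\qquad r_0=\frac1{32A\Lambda}.$$
Choose $\delta_0$ small enough that $8\delta\le r\le r_0/4$. Let $U$ be the disc whose diameter is the real interval $[r/2,r_0]$. On $U$ we have $\operatorname{Re}t\ge4\delta$ and $|t|^2\le2r_0\operatorname{Re}t$. So both $U$ and $\Lambda U$ lie in $\Gamma$. In particular the preceding estimate applies, and
$$W(r)\ge\tfrac14c_1\,\delta\,r^{m-D}.\tag{3.10}$$

*Step 3: an upper bound.* On $U$, define the holomorphic function
$$F(t)=\Big(\frac rt\Big)^D\frac{W(t)}{\delta\,r^{m-D}} .$$
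By (iv) and (3.9),
$$|W(t)|\le C\kappa(t)\big(\delta|t|^{m-D}+|t|^{m+2-D}\big).$$
On $U$ we have $|t|\ge\operatorname{Re}t\ge r/2$. Since also $m+2-D\le0$ and $r^2\le\delta$, it follows that $|F|\le C$ on $U$.

Let $J$ be the middle half of the real diameter of $U$, so that $J\subset[r_0/4,r_0]$. For $t\in J$, apply (3.7) with $\theta=\pm1$. It shows that the four points $\pm tv$ and $\pm\Lambda tv$ are at distance at least $r_0/24$ from $K$. By (3.6) and Lemma 3.8, $|W|\le Ce^{-cT}$ on $J$. Since $r^{2D-m}\le r^2\le\delta$, also $|F|\le Ce^{-cT}$ on $J$.

Rescale $U$ to the unit disc. Then $J$ becomes $[-\frac12,\frac12]$, and $r$ becomes $-1+x$ with $r/r_0\le x\le2/7$. By Hopf's lemma in this fixed slit disc, the harmonic measure of the slit from $-1+x$ is at least $cx$. The two-constants theorem and (3.10) now give
$$c_1/4\le|F(r)|\le Ce^{-cTr}.$$
Thus $r\le C/T$, and $\delta=r^2/c_0^2\le CT^{-2}$. ∎

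*Proof of Proposition 3.4.* Take $\delta_0$ from Lemma 3.10. If $T>C(\delta_0)$, then $\delta<\delta_0$ by Lemma 3.9, and Lemma 3.10 applies. ∎

### 3.6. The Estimator

The distance $\|P-P'\|$ is at most the $L^1$ distance between the convolutions of $P$ and $P'$ with a standard Gaussian. The family of laws $\mu*\nu$ is therefore separable for this distance. Taking the first approximate minimiser in a dense sequence makes $M_n$ measurable.

**Lemma 3.11.** *Two closed submanifolds of reach at least $\tau$, at Hausdorff distance $\delta<\tau$, are homotopy equivalent.*

*Proof.* Let $\pi_i$ be the nearest point map onto $M_i$. For $x\in M_1$, the segment from $x$ to $\pi_1\pi_2x$ has length at most $2\delta$ and both ends on $M_1$. It therefore stays within $\delta$ of $M_1$. Projecting these segments by $\pi_1$ gives a homotopy from the identity to $\pi_1\pi_2$. The same argument applies to $\pi_2\pi_1$. ∎

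*Proof of Theorem 2.4.* Let $P=\mu*\nu$. The distance $\|P_n-P\|$ is at most the largest discrepancy between $P_n$ and $P$ on a half-space, and half-spaces have VC dimension $d+1$. By the VC bound and the bounded differences inequality [7, Chapters 2–4], for uncorrupted data this discrepancy is at most
$$C\sqrt{(d+\log(1/\alpha))/n}$$
with probability at least $1-\alpha$, where $C$ is absolute. Corruption adds at most $\eta$. On this event,
$$\|\mu*\nu-\mu_n*\nu_n\|\le2\|P_n-P\|+1/n\le C\varepsilon.\tag{3.11}$$

Let $T$ be the largest integer with $T^{-4T}\ge C\varepsilon$. For small $\varepsilon$ we have $T\ge c\log(1/\varepsilon)/\log\log(1/\varepsilon)$. Proposition 3.4 gives the Hausdorff bound. For small $\varepsilon$ this bound is less than $\tau$, and Lemma 3.11 gives the homotopy equivalence. ∎

*Proof of Theorem 2.6.* By (3.11) and Lemma 3.11, it suffices to find $\varepsilon_0>0$ such that $\|\mu_1*\nu_1-\mu_2*\nu_2\|\le\varepsilon_0$ implies $d_H(M_1,M_2)<\tau$. Here $\mu_1,\mu_2\in\mathcal K$, $\nu_1\in\mathcal N_\sigma$, and $\nu_2$ is isotropic.

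If there is no such $\varepsilon_0$, take a sequence of counterexamples with distances tending to zero, and pass to weak limits $\mu_1,\mu_2\in\mathcal K$. By Lemma 3.5,
$$\widehat\mu_1(k\omega)\,\widehat\mu_2(k\omega')=\widehat\mu_1(k\omega')\,\widehat\mu_2(k\omega)$$
for all small $k$ and all unit vectors $\omega,\omega'$. Lemma 3.2 gives $\mu_1=\mu_2$.

In each counterexample, however, one measure gives mass at least $a(\tau/2)^m$ to a ball of radius $\tau/2$, while the other gives no mass to the concentric open ball of radius $\tau$. Along a subsequence the centres converge, so the two limits must differ. ∎

### 3.7. The Lower Bound

*Proof of Theorem 2.7.* For an integer $N\ge2$, let $f(x)=N^{-2}\operatorname{Re}(x_1+ix_2)^N$ on $\mathbb R^{m+1}$. Let $X$ be uniform on $S^m$, and let $\mu_\pm$ be the law of $\frac12(X,\pm f(X))\in\mathbb R^{m+2}\subset\mathbb R^d$.

On the unit ball, $|f|\le N^{-2}$, $|\nabla f|\le N^{-1}$ and $\|\nabla^2f\|\le1$. By (3.5), the supports $M_\pm$ have reach bounded below by an absolute constant. They are uniformly bi-Lipschitz images of $S^m$, so (2.1) holds with constants depending only on $m$.

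We have $f(e_1)=N^{-2}$, and $f\ge0$ on the part of $S^m$ within $N^{-2}$ of $e_1$. Hence $d_H(M_+,M_-)\ge1/(2N^2)$.

Let $R_\theta$ be the rotation through $\theta$ in the first two coordinates. Then $R_{2\pi/N}$ preserves $\mu_+$, and $R_{\pi/N}$ carries it to $\mu_-$. If $Q$ is a polynomial of degree less than $N$, then $\theta\mapsto\int Q\circ R_\theta\,d\mu_+$ is a trigonometric polynomial of degree less than $N$ with period $2\pi/N$. It is therefore constant. So all moments of $\beta=\mu_+-\mu_-$ of order less than $N$ vanish.

Let $g$ be the density of $\nu$. By the Cauchy–Schwarz inequality,
$$\|\beta*g\|_{L^1}^2\le\int\frac{(\beta*g)^2}{g}=\iint e^{x\cdot y/\sigma_0^2}\,d\beta(x)\,d\beta(y)\le4\sum_{j\ge N}\frac{\sigma_0^{-2j}}{j!}\le\Big(\frac CN\Big)^N .$$
Take $N=\lceil3\log n/\log\log n\rceil$. For large $n$ we get $\|\beta*g\|_{L^1}\le1/n$, so the laws of the two samples are within $1/2$ in total variation. By Le Cam's two-point inequality, every estimator has risk at least $c/N^2$ under one of them. ∎
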